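\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}[section]

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\amb}{\operatorname{amb}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}

\title{Fitting Tree Metrics and Ultrametrics within a Constant Factor\\ in One Pass and Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

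\begin{document}
\maketitle

\begin{abstract}
In numerical taxonomy we are given the pairwise distances $D$ among $n$ points, and we seek a tree metric or an ultrametric $T$ that minimizes $\|T-D\|_p$. The classical objectives are total error ($p=1$) and least squares ($p=2$). Carmel, Das, Kipouridis and Pipis recently considered these problems when the distances arrive as a stream and only $\Ot(n)$ memory is available. They obtained constant factors for $p=0$ and $p=\infty$. For $p=1$ their factor is $O(\Delta/\delta)$, where $\Delta$ and $\delta$ are the largest and smallest gaps between input distances. This can be polynomial in $n$.

We obtain a constant factor, namely $O(p^2)$, for every fixed $p\in[1,\infty)$.
\begin{itemize}
\item For ultrametrics, one pass and $\Ot(n)$ space suffice.
\item For tree metrics, one pass and $\Ot(n)$ space suffice when $1\le p\le 2$. Two passes suffice for larger $p$.
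\item The algorithms are combinatorial and run in $\Ot(n^2)$ total time, which is near-linear in the input size. Even for $p=1$ and with unrestricted memory, the published constant-factor algorithms solve a large linear program.
\item In turnstile streams, the one-pass space complexity of a constant-factor approximation is $\widetilde\Theta(n^{\max\{1,\,2-2/p\}})$ for both problems.
\end{itemize}
\end{abstract}

\section{Introduction}

A hierarchical clustering describes a data set at all resolutions at once. When its merges are labeled with heights it defines an \emph{ultrametric}: the distance between two points is the height at which they first share a cluster. A \emph{tree metric} is the more general path metric of a tree with arbitrary edge lengths, and it is the standard model of evolutionary distance. Measured distances rarely have either form exactly, so one looks for the closest tree. Cavalli-Sforza and Edwards~\cite{CE67} posed this problem in 1967 with the least-squares objective.

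The input has $\binom n2$ entries, whereas the output tree has $O(n)$ edges. It is natural to ask whether a good tree can be found by reading each entry once and using little more memory than the tree itself occupies. This is the semi-streaming model, which Carmel, Das, Kipouridis and Pipis~\cite{CDKP25} introduced to numerical taxonomy. For ultrametrics they gave one-pass constant-factor approximations of the number of errors ($\ell_0$) and of the largest error ($\ell_\infty$). With a second pass they extended both to tree metrics.

The $\ell_0$ objective ignores the sizes of the errors, and the $\ell_\infty$ objective ignores their number. Much less is known for objectives that weigh one against the other. For $\ell_1$, the guarantee of~\cite{CDKP25} is $O(\Delta/\delta)$, where $\Delta$ and $\delta$ are the largest and smallest differences between distinct input distances. If all distances are distinct, then $\Delta/\delta=\Omega(n^2)$. For least squares we know of no streaming result. In this paper we give one-pass constant-factor approximations for both objectives, for ultrametrics as well as tree metrics.

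\subsection{Other Related Works}

\paragraph{Ultrametrics and tree metrics.}
For $\ell_\infty$, an optimal ultrametric can be found in polynomial time~\cite{FKW95}. Agarwala et al.~\cite{ABF99} reduced tree metrics to ultrametrics at the loss of a constant factor. For finite $p$, Ailon and Charikar~\cite{AC11} obtained the factor $O((\log n\log\log n)^{1/p})$. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup~\cite{CDK24} gave the first constant factor for $\ell_1$, and An, Kao, Lee and Lee~\cite{AKLL25} improved it to $25.7846$ for ultrametrics. These three results round a linear program with $\Theta(n^2)$ variables for each distinct input distance. For $\ell_0$, constant factors appear in~\cite{CFLM22,CG24,Kip23}.

\paragraph{Correlation clustering.}
With only two distinct distances, ultrametric fitting becomes correlation clustering. This case is well understood in streams~\cite{ACG21,AW22,AKP25}. In the general problem, the clusterings at different thresholds must be nested, and the cost of an error depends on the range of thresholds over which it persists.

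\subsection{Our Contributions}

We study the following problems for a fixed $p\in[1,\infty)$.

\medskip
\noindent{\bf Problem:} $\ell_p$ Best-Fit Ultrametrics/Tree-Metrics.\\
{\bf Input:} A set $V$ of $n$ points and positive distances $D(uv)$, given as $O(\log n)$-bit integers.\\
{\bf Desired Output:} An ultrametric (resp.\ tree metric) $T$ on $V$ that minimizes
\[
\|T-D\|_p=\Big(\sum_{uv\in\binom V2}|T(uv)-D(uv)|^p\Big)^{1/p}.
\]

The entries arrive in an arbitrary order. Our space bounds include the computation after the stream. In approximation factors, $O(\cdot)$ hides only absolute constants, which we have not tried to optimize.

\begin{theorem}\label{thm:ultra}
For every fixed $p\in[1,\infty)$, $\ell_p$ Best-Fit Ultrametrics can be $O(p^2)$-approximated w.h.p.\ in one pass and $\Ot(n)$ space. The algorithm spends $\Ot(1)$ time per entry and $\Ot(n^2)$ time after the stream.
\end{theorem}

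The information stored during the pass does not depend on $p$, so the norm may be chosen afterwards.

All tree-metric algorithms of~\cite{CDKP25} need two passes, because the reduction to ultrametrics must know one row of $D$ in advance. We remove the extra pass for a range of norms that includes total error and least squares.

\begin{theorem}\label{thm:tree}
For every fixed $p\in[1,2]$, $\ell_p$ Best-Fit Tree-Metrics can be $O(1)$-approximated w.h.p.\ in one pass and $\Ot(n)$ space. For fixed $p>2$, two passes give the factor $O(p^2)$. The running times are as in Theorem~\ref{thm:ultra}.
\end{theorem}

The running time is of interest even when memory is unrestricted. To our knowledge, no near-linear-time constant-factor approximation was known for any $p\in[1,\infty)$.

\begin{corollary}
For every fixed $p\in[1,\infty)$, both problems have randomized constant-factor approximation algorithms that run in $\Ot(n^2)$ time.
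\end{corollary}

The one-pass part of Theorem~\ref{thm:tree} comes from an algorithm for \emph{turnstile} streams, in which the entries may be repeatedly increased and decreased. In this model we determine the space complexity up to logarithmic factors.

\begin{theorem}\label{thm:turnstile}
For every fixed $p\in[1,\infty)$, both problems can be $O(p^2)$-approximated w.h.p.\ in one pass over a turnstile stream, using $\Ot(n^{\max\{1,\,2-2/p\}})$ space, $\Ot(1)$ time per update, and $\Ot(n^2)$ time after the stream.
\end{theorem}

\begin{theorem}\label{thm:lower}
Fix $p\in[1,\infty)$ and $\alpha\ge1$. A one-pass turnstile algorithm that outputs an $\alpha$-approximate solution to either problem with probability at least $2/3$ needs $\Omega(n^{\max\{1,\,2-2/p\}})$ bits.
\end{theorem}

Thus $p=2$ is the exact threshold for near-linear space in turnstile streams. For $p>2$, Theorems~\ref{thm:ultra} and~\ref{thm:lower} separate the two stream models. We leave open whether tree metrics with $p>2$ can be fitted in one pass and $\Ot(n)$ space when each entry arrives once.

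\subsection{Technique Overview}

\subsubsection{Why previous approaches do not suffice}

The linear program of~\cite{AC11,CDK24,AKLL25} is larger than the input, and no way to solve it in $\Ot(n)$ space is known. The $\ell_0$ algorithm of~\cite{CDKP25} depends only on the order of the distances. For $p\ge1$ their values matter. When a small cluster conflicts with a large one, the right cluster to give up depends on how long each of them persists, and on $p$.

\subsubsection{Our techniques}

\paragraph{Sketches.}
For every vertex $u$ and each of $O(\log n)$ scales $k$, we keep a sample of $O(\log n)$ of the roughly $k$ nearest neighbors of $u$, together with its radius. This is a variant of the sketch of~\cite{CDKP25}, and it is related to Cohen's least-element lists~\cite{Coh97}. Our contribution is the way it is decoded. If the samples of $u$ and $v$ largely agree, then $u$ and $v$ should be merged by the time we reach the larger of the two radii, up to noise.

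\paragraph{Delays.}
The noise is unknown, so we compensate for it by adding a \emph{delay} $y_{u,k}$ to each radius. We require only that six-hop neighborhoods in the resulting graphs do not grow earlier than the radii allow. This is a covering problem with $\Ot(n)$ variables, and the true noise is a feasible solution. We solve it with a randomized rule in the style of Pitt's vertex cover algorithm~\cite{Pit85,KY13}. This is the only step that uses $p$.

\paragraph{Stable levels.}
The delays define an implicit distance matrix $B$. We compare it with a near-optimal ultrametric. At a level where the optimal cluster of a vertex is not growing quickly, $B$ describes that cluster correctly. A cluster can grow quickly only a constant number of times before its size doubles. Summing over the doublings with a Hardy-type inequality costs a factor $O(p)$ rather than $O(\log n)$. Hence both $B$ and its five-hop bottleneck closure $B^{(5)}$ are close to the optimum.

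\paragraph{Majority linkage.}
We then repeatedly merge two clusters when a large majority of the pairs between them are close in $B$. We prove that the result $T$ satisfies $\|T-B\|_p\le46p\,\|B-B^{(5)}\|_p$ for \emph{every} matrix $B$. This is an $\ell_p$ analogue of Gromov's tree approximation lemma~\cite{Gro87}, with $p$ in place of $\log n$; see~\cite{YG23} for a different $\ell_1$ analogue. The reason is that every cluster we build is a vertex expander. Median-type linkage rules are known~\cite{BLG14}, and tracking a dense core inside each cluster is an idea from~\cite{CDK24}.

\paragraph{Refinement.}
A linear sketch cannot find nearest neighbors exactly. However, after the stream we can subtract any tentative solution from it. This yields approximate nearest neighbors whose error is a small fraction of the error of that solution. Our decoder tolerates such noise, so each round halves the error until it is $O(p^2)$ times the optimum. The outer loop resembles model-based compressive sensing~\cite{BCDH10}. Linearity also lets us apply the reduction from tree metrics after the stream has ended.

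\section{Preliminaries}

A \emph{matrix} is a symmetric function on pairs of points of $V$, with value $0$ on the pairs $uu$. Norms are taken over unordered pairs, and $x_+=\max\{x,0\}$. The input has entries in $\{1,\dots,W\}$ for a known $W=n^{O(1)}$. In the basic stream model, each pair $(uv,D(uv))$ arrives once. In the turnstile model, the matrix starts at zero and each update adds an integer to one entry. Intermediate values are polynomially bounded, and $D$ is the final matrix.

The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$ and factors that depend only on $p$. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for any desired constant $c$.

An ultrametric is a nonnegative matrix with $T(uv)\le\max\{T(uw),T(wv)\}$ for all $u,v,w$. A tree metric is the restriction to $V$ of the path metric of a tree with nonnegative edge lengths. We allow zero distances in intermediate steps and in the optimum, but our final outputs have positive distances. Both kinds of metric are stored as trees of size $O(n)$ that answer distance queries in $\Ot(1)$ time.

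Let $\OPT$ be the optimal ultrametric error. Take an optimal ultrametric, round its distances to the nearest integer, and clamp them to $[1,W]$. This monotone map preserves the ultrametric inequality and at most doubles each error. We call the result $T^*$, so that $\|T^*-D\|_p\le2\,\OPT$. Since $T^*-D$ is integral, either $\OPT=0$ or $\OPT\ge1/2$. For a real \emph{level} $t$, let
\[
C_t(u)=\{v: T^*(uv)\le t\},\qquad c_t(u)=|C_t(u)|.
\]
Thus $C_0(u)=\{u\}$, and $C_t(u)=\emptyset$ for $t<0$. The nonempty sets $C_t(u)$ are the \emph{clusters} of $T^*$.

For a nonnegative matrix $B$ and $t\ge0$, let $G_t$ be the graph of the pairs with $B(uv)\le t$. Let $N^h_t(u)$ be the set of vertices within $h$ hops of $u$ in $G_t$, including $u$, and let $N_t(u)=N^1_t(u)$. Define
\[
B^{(5)}(uv)=\min\{t\ge0: v\in N_t^5(u)\}.
\]
Clearly $B^{(5)}\le B$, with equality if $B$ is an ultrametric.

\section{\texorpdfstring{$\ell_p$}{lp} Ultrametrics}

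This section proves Theorem~\ref{thm:ultra}. We allow the stored distances to be inaccurate, since Section~\ref{sec:turnstile} needs this generality.

\subsection{Construction of Sketches}

Let $\eps=1/100$, and let $L=\Theta(\log n)$ be a sufficiently large integer. The set of \emph{scales} is
\[
\Sc=\{(1+\eps)^j/2: j=0,1,2,\dots\}\cap[1/2,n].
\]
For each $k\in\Sc$ we place $\lceil Ln/k\rceil$ \emph{tokens of scale $k$} on independent, uniformly random vertices. A vertex may carry several tokens. This lets us treat small and large clusters alike. There are $O(nL)$ tokens in total.

For a nonnegative vector $x$ indexed by $V\times\Sc$, define the weighted $\ell_p$ norm
\[
\cost(x)=\Big(\sum_{u\in V}\sum_{k\in\Sc}k\,x_{u,k}^p\Big)^{1/p}.
\]

\begin{definition}[sketch]\label{def:sketch}
Let $e=(e_{u,k})$ be nonnegative integers, fixed before the tokens are placed. Suppose that every vertex $u$ assigns a value in $\{0,\dots,W\}$ to every token, and that the value of a token of scale $k$ placed on $v$ differs from $D(uv)$ by at most $e_{u,k}$. The values may depend arbitrarily on all the tokens. Let $\Lambda_k(u)$ be the $L$ tokens of scale $k$ to which $u$ assigns the smallest values, with ties broken arbitrarily. Let $r_k(u)$ be the largest of these $L$ values. The lists $\Lambda_k(u)$ and radii $r_k(u)$ form a \emph{sketch of accuracy $e$}.
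\end{definition}

\begin{claim}\label{clm:stream}
In the basic model, a sketch of accuracy $0$ can be computed in one pass and $\Ot(n)$ space, w.h.p.\ with $\Ot(1)$ time per entry.
\end{claim}
\begin{proof}
Keep $\Lambda_k(u)$ in a heap of capacity $L$, and first offer it the tokens on $u$ with value $0$. When $D(uv)$ arrives, offer the tokens on $v$ to the heaps of $u$, and vice versa. W.h.p.\ every vertex carries $O(L)$ tokens of each scale.
\end{proof}

The rest of the section shows how to decode a sketch. The decoder does not need to know $e$.

\begin{theorem}\label{thm:decode}
From a sketch of accuracy $e$ we can compute, in $\Ot(n^2)$ time and $\Ot(n)$ space, an ultrametric $T$ with distances in $\{1,\dots,W\}$ such that w.h.p.
\[
\|T-D\|_p=O(p^2)\cdot(\OPT+\cost(e)).
\]
\end{theorem}

We first quantify the noise. Let $\theta_{u,k}$ be the least integer $\theta\ge0$ such that at most $\eps k$ vertices $v$ have $|D(uv)-T^*(uv)|>\theta$. Put
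\[
\eta_{u,k}=\theta_{u,k}+e_{u,k}.
\]
The integer vector $\eta$ does not depend on the tokens, and it appears only in the analysis.

\begin{claim}\label{clm:noise}
$\cost(\eta)=O(\OPT+\cost(e))$.
\end{claim}
\begin{proof}
Let $m_u(x)$ be the number of $v$ with $|D(uv)-T^*(uv)|>x$. If $\theta_{u,k}>x\ge0$, then $k<m_u(x)/\eps$. The scales below this bound sum to $O(m_u(x))$. Hence
\[
\sum_k k\,\theta_{u,k}^p=\int_0^\infty px^{p-1}\sum_{k:\,\theta_{u,k}>x}k\;dx=O(1)\sum_v|D(uv)-T^*(uv)|^p .
\]
Sum over $u$ and apply the triangle inequality for $\cost$.
\end{proof}

Let $\tau_k(S)$ be the number of tokens of scale $k$ on a set $S\subseteq V$. For a fixed $S$, the Chernoff bound gives w.h.p.
\begin{equation}\label{eq:conc}
\big|\tau_k(S)-L|S|/k\big|\le\eps L\max\{1,|S|/k\}.
\end{equation}
From now on we assume~\eqref{eq:conc} for every scale $k$ and for the following polynomially many sets, none of which depends on the tokens:
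\begin{itemize}
\item the clusters of $T^*$;
\item the sets $\{v:|D(uv)-T^*(uv)|>\theta_{u,k}\}$, for $u\in V$;
\item the sets $(C\setminus C')\cup\{v\in C:\eta_{v,k}>x\}$, for clusters $C'\subseteq C$ and real $x$.
\end{itemize}
A token of scale $k$ placed on $v$ is \emph{corrupt for $u$} if the value that $u$ assigns to it differs from $T^*(uv)$ by more than $\eta_{u,k}$. By the second item, at most $2\eps L$ tokens of each scale are corrupt for $u$.

\begin{claim}\label{clm:basic}
For all vertices $u,v$, scales $k$ and levels $t$:
\begin{enumerate}
\item[(a)] If $|\Lambda_k(u)\cap\Lambda_k(v)|\ge L/2$, then $T^*(uv)\le\max\{r_k(u)+\eta_{u,k},\,r_k(v)+\eta_{v,k}\}$.
\item[(b)] If $c_t(u)\ge(1+4\eps)k$, then $r_k(u)\le t+\eta_{u,k}$.
\item[(c)] If $c_t(u)<(1-3\eps)k$, then $r_k(u)>t-\eta_{u,k}$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Some common token is corrupt for neither vertex. Apply the ultrametric inequality through the vertex that carries it.

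(b) The cluster $C_t(u)$ carries at least $(1-\eps)(1+4\eps)L\ge(1+2\eps)L$ tokens. At least $L$ of them are not corrupt for $u$, and these have value at most $t+\eta_{u,k}$.

(c) The set $C_t(u)$ carries fewer than $(1-2\eps)L$ tokens. So $\Lambda_k(u)$ contains a token outside $C_t(u)$ that is not corrupt for $u$. Its value exceeds $t-\eta_{u,k}$.
\end{proof}

\subsection{Computing Delays}

Every token serves as a \emph{hub}. If a token of scale $k$ is placed on $w$, its \emph{members} are the vertices $u$ such that $\Lambda_k(u)$ contains the token and $|\Lambda_k(u)\cap\Lambda_k(w)|\ge3L/4$. Each vertex is a member of at most $L|\Sc|$ hubs, and all memberships can be listed in $\Ot(n)$ time. The lists of two members of a hub share at least $L/2$ tokens, so Claim~\ref{clm:basic}(a) applies to them.

Given nonnegative integer \emph{delays} $y=(y_{u,k})$, define for $u\ne v$
\begin{equation}\label{eq:B}
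B(uv)=\min\Big\{W,\ \min_k\ \max\{r_k(u)+y_{u,k},\ r_k(v)+y_{v,k}\}\Big\},
\end{equation}
where $k$ ranges over the scales at which $u$ and $v$ share a hub. If there is no such scale, then $B(uv)=W$. The graphs $G_t$ and the sets $N^h_t(u)$ now refer to this matrix.

We never store $B$. An entry can be computed in $\Ot(1)$ time. For $t<W$, a breadth-first search in $G_t$ takes $\Ot(n)$ time: search the vertex--hub incidence graph, keeping only the memberships with $r_k(u)+y_{u,k}\le t$.

\begin{definition}[feasible delays]
The vector $y$ is \emph{feasible} if $|N^6_t(u)|\le\frac54k$ for all $u\in V$, all $k\in\Sc$, and all $0\le t<r_k(u)-y_{u,k}$.
\end{definition}

By integrality it is enough to check $t=r_k(u)-y_{u,k}-1$. Increasing any delay preserves every condition that already holds.

Algorithm~\ref{alg:delay} repairs the conditions one at a time. For an index $i=(x,k')\in V\times\Sc$, write $y_i^+=\max\{1,2y_i\}$. Let $\Delta_i=k'\big((y_i^+)^p-y_i^p\big)$ be the increase in $\cost(y)^p$ caused by replacing $y_i$ with $y_i^+$.

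\begin{algorithm}[ht]
\caption{\textsc{Delays}}\label{alg:delay}
\begin{algorithmic}[1]
\State $y\gets0$
\ForAll{$(u,k)\in V\times\Sc$}
\While{$t:=r_k(u)-y_{u,k}-1\ge0$ and $|N_t^6(u)|>\frac54k$}
\State Build a breadth-first tree of $N^6_t(u)$ rooted at $u$, with a witnessing hub for each edge.
\State For $v\in N_t^6(u)$, let the multiset $I_v$ consist of $(u,k)$ and, for each edge $xx'$ on the path from $u$ to $v$, the indices $(x,k')$ and $(x',k')$, where $k'$ is the scale of its hub.
\State Let $f_i$ be the total multiplicity of index $i$ in all the $I_v$.
\State Choose $i$ with probability proportional to $f_i/\Delta_i$, and set $y_i\gets y_i^+$.
\EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:delay}
In $\Ot(n^2)$ time and $\Ot(n)$ space we can find a feasible $y$ such that w.h.p.\ $\cost(y)=O(\cost(\eta))$.
\end{lemma}
\begin{proof}
An index with $f_i>0$ has $y_i<W$, so each delay is raised $O(\log W)$ times. Thus there are $\Ot(n)$ iterations and tests. Each takes $\Ot(n)$ time, because the $f_i$ are sums of subtree sizes in the breadth-first tree. The final vector is feasible.

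Call an index $i$ \emph{deficient} if $y_i<\eta_i$. Fix an iteration and let $N=N^6_t(u)$. We claim that $I_v$ contains a deficient index for at least $|N|/6$ vertices $v\in N$.

This is clear if $(u,k)$ is deficient. Otherwise $t<r_k(u)-\eta_{u,k}$, and Claim~\ref{clm:basic}(b) gives $c_t(u)<1.04k<\frac56|N|$. Take any $v\in N\setminus C_t(u)$. Its path contains an edge $xx'$ with $T^*(xx')>t$. Let $k'$ be the scale of the hub of this edge. By Claim~\ref{clm:basic}(a), one endpoint, say $x$, satisfies
\[
r_{k'}(x)+\eta_{x,k'}>t\ge r_{k'}(x)+y_{x,k'}.
\]
So $(x,k')$ is deficient, and the claim follows.

Let $Z=\sum_if_i/\Delta_i$. Given the past, the expected increase of $\cost(y)^p$ in this iteration is $\sum_if_i/Z\le13|N|/Z$. Deficient indices contribute at least $|N|/(6Z)$ to this expectation. Raising a deficient index leaves $y_i\le2\eta_i$, since $\eta_i$ is a positive integer. So over the whole run, such raises contribute at most $2^p\cost(\eta)^p$. Summing over the boundedly many iterations gives
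\[
\E[\cost(y)^p]\le78\cdot2^p\cost(\eta)^p.
\]
Run the algorithm $O(\log n)$ times and keep the cheapest result. Markov's inequality completes the proof. Computing the probabilities and costs within a factor $2$ affects only the constant.
\end{proof}

\subsection{Stable Levels}

We show next that every feasible vector of small cost gives an accurate matrix $B$.

\begin{lemma}\label{lem:sandwich}
Let $y$ be feasible and let $z=y+\eta$. Then
\[
\|(B-T^*)_+\|_p+\|(T^*-B^{(5)})_+\|_p=O(p)\cdot\cost(z).
\]
\end{lemma}

Throughout this subsection, $M$ ranges over the powers of two in $[1,n]$. Let
\[
z_u(M)=\max\{z_{u,k}: k\in\Sc,\ M/2\le k\le4M\}.
\]
The values of $M$ whose range contains a given $k$ sum to at most $4k$. Hence $\sum_{u,M}Mz_u(M)^p\le4\cost(z)^p$.

The maximal clusters of $T^*$ with fewer than $2M$ vertices partition $V$. We call them \emph{$M$-cells}. For an $M$-cell $P$, let $\zeta_P$ be the $(\lfloor\eps M\rfloor+1)$-th largest value of $z_v(M)$ over $v\in P$, or $0$ if $P$ has too few vertices. Then at most $\eps M$ vertices of $P$ have $z_v(M)>\zeta_P$, and $|P|\zeta_P^p\le(2/\eps)\sum_{v\in P}z_v(M)^p$. For $u\in P$ put
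\[
\sigma_u(M)=z_u(M)+\zeta_P.
\]
The preceding bounds give
\begin{equation}\label{eq:sigma}
\Big(\sum_{u,M}M\,\sigma_u(M)^p\Big)^{1/p}=O(\cost(z)).
\end{equation}

\begin{definition}[stable]\label{def:stable}
Let $s\ge0$ and $m=c_s(u)$. Let $M$ satisfy $M\le m<2M$, and let $\sigma=\sigma_u(M)$. The vertex $u$ is \emph{stable at level $s$} if
\[
c_{s-2\sigma}(u)\ge(1-\eps)m\qquad\text{and}\qquad c_{s+2\sigma}(u)\le(1+\eps)m .
\]
\end{definition}

\begin{claim}\label{clm:stable}
Let $u$ be stable at level $s$, and let $C=C_s(u)$.
\begin{enumerate}
\item[(a)] $N_s(u)$ contains at least $0.98|C|$ vertices of $C$, including all those that are stable at level $s$.
\item[(b)] $|N_s^6(u)|\le1.5|C|$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $m,M,\sigma$ be as in Definition~\ref{def:stable}, and let $C^-=C_{s-2\sigma}(u)$. This set is nonempty, so it contains $u$.

(a) Let $k$ be the largest scale with $(1+4\eps)k\le(1-\eps)m$. It exists because $1/2$ qualifies. By maximality,
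\[
k\le m\le\frac{(1+\eps)(1+4\eps)}{1-\eps}\,k\le(1+7\eps)k.
\]
In particular $M/2\le k\le4M$. Since $C$ lies in the $M$-cell of $u$, at most $\eps m$ vertices $v\in C$ have $z_{v,k}>\sigma$, and $u$ is not among them. By~\eqref{eq:conc}, $\tau_k(C)\le(1+9\eps)L$.

Call $v\in C$ \emph{aligned} if at least $(1-2\eps)L$ tokens of $\Lambda_k(v)$ lie in $C$. Call it \emph{ready} if, in addition, $r_k(v)+y_{v,k}\le s$. Both notions depend only on $C$ and $s$.

Let $v\in C^-$ have $\eta_{v,k}\le\sigma$. Claim~\ref{clm:basic}(b) gives $r_k(v)\le s-2\sigma+\eta_{v,k}$. A token of $\Lambda_k(v)$ that is not corrupt for $v$ is therefore at $T^*$-distance at most $r_k(v)+\eta_{v,k}\le s$ from $v$, and so it lies in $C$. Thus $v$ is aligned. If $z_{v,k}\le\sigma$, then $v$ is also ready. It follows that $u$ is ready, and so are all but $2\eps m$ vertices of $C$. Repeating the argument with any other stable vertex of $C$ in place of $u$ shows that it is ready too.

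It remains to show that two ready vertices are adjacent in $G_s$. The lists of any two aligned vertices share at least
\[
2(1-2\eps)L-(1+9\eps)L=(1-13\eps)L\ge3L/4
\]
tokens in $C$. The vertices of $C$ that are not aligned lie in $(C\setminus C^-)\cup\{v\in C:\eta_{v,k}>\sigma\}$. This set has size at most $2\eps m\le3\eps k$, so by~\eqref{eq:conc} it carries at most $4\eps L$ tokens. Hence the lists of two ready vertices share a token placed on an aligned vertex. Both are members of that hub, and~\eqref{eq:B} shows that they are adjacent in $G_s$.

(b) Note that $(1+\eps)^2/(1-3\eps)\le1.1$. Let $k'$ be the smallest scale with $(1-3\eps)k'>(1+\eps)m$. If there is none, then $n\le1.1m$ and we are done. Otherwise $m\le k'\le1.1m$, so $z_{u,k'}\le\sigma$. Claim~\ref{clm:basic}(c) at level $s+2\sigma$ gives
\[
r_{k'}(u)>s+2\sigma-\eta_{u,k'}\ge s+y_{u,k'}.
\]
By feasibility, $|N_s^6(u)|\le\frac54k'\le1.5m$.
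\end{proof}

\begin{claim}\label{clm:pair}
If $T^*(uv)\le s<B(uv)$ or $B^{(5)}(uv)\le s<T^*(uv)$, then $u$ or $v$ is unstable at level $s$.
\end{claim}
\begin{proof}
Suppose both are stable. The first case contradicts Claim~\ref{clm:stable}(a). In the second case $C_s(u)$ and $C_s(v)$ are disjoint, and we may assume $c_s(u)\le c_s(v)$. The set $N^6_s(u)$ contains both $N_s(u)$ and $N_s(v)$. So it has at least $1.96\,c_s(u)$ elements, contradicting Claim~\ref{clm:stable}(b).
\end{proof}

For $i\in\{1,\dots,n\}$, let $\mu_u(i)=\sum_{M>i/8}\sigma_u(M)$.

\begin{claim}\label{clm:measure}
The set of levels $s\ge0$ at which $u$ is unstable and $\max\{c_s(u),|N_s^5(u)|\}\ge i$ has Lebesgue measure $O(\mu_u(i))$.
\end{claim}
\begin{proof}
Fix $M$ and let $\sigma=\sigma_u(M)$. Mark the first level at which $c_t(u)\ge j\eps M$, for each $j=1,\dots,3/\eps$ for which there is one. Suppose $u$ is unstable at $s$ and $M\le c_s(u)<2M$. Then $c_t(u)$ grows by more than $\eps M$ between $s-2\sigma$ and $s$, or between $s$ and $s+2\sigma$. In either case $s$ is within $2\sigma$ of a marked level. These levels $s$ therefore have measure at most $12\sigma/\eps$. Summing over $M>i/8$ accounts for all unstable levels with $c_s(u)\ge i/4$.

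Now consider levels with $c_s(u)<i/4$ and $|N^5_s(u)|\ge i$. Fix a scale $k\in[i/2,2i/3]$. Since $\frac54k<i$, feasibility gives $s\ge r_k(u)-y_{u,k}$. Claim~\ref{clm:basic}(c) gives $s<r_k(u)+\eta_{u,k}$. So these levels have measure at most $z_{u,k}$. This is at most $\sigma_u(M)$ for the power of two $M\in(i/2,i]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sandwich}]
For each $u$, sort $V$ by increasing $T^*$-distance from $u$, and let $\pi_u(v)$ be the position of $v$. If $s\ge T^*(uv)$, then $c_s(u)\ge\pi_u(v)$ and $c_s(v)\ge\pi_v(u)$. Claims~\ref{clm:pair} and~\ref{clm:measure} give
\[
(B-T^*)_+(uv)=O\big(\mu_u(\pi_u(v))+\mu_v(\pi_v(u))\big).
\]
If we sort by $B^{(5)}$ instead and use $|N_s^5(\cdot)|$ in place of $c_s(\cdot)$, we get the same bound for $(T^*-B^{(5)})_+(uv)$. Each $\pi_u$ is a bijection, so both norms are $O\big((\sum_{u,i}\mu_u(i)^p)^{1/p}\big)$.

Set $\sigma_u(M)=0$ for $M\notin[1,n]$. For $M\le i<2M$ we have $\mu_u(i)\le\sum_{d\ge-2}\sigma_u(2^dM)$. By Minkowski's inequality,
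\[
\Big(\sum_{u,i}\mu_u(i)^p\Big)^{1/p}
\le\sum_{d\ge-2}\Big(\sum_{u,M}M\,\sigma_u(2^dM)^p\Big)^{1/p}
\le\sum_{d\ge-2}2^{-d/p}\,\Big(\sum_{u,M}M\,\sigma_u(M)^p\Big)^{1/p}.
\]
The geometric series is at most $8p$, and~\eqref{eq:sigma} completes the proof.
\end{proof}

\subsection{Majority Linkage}

In this subsection $B$ is an arbitrary nonnegative matrix. A \emph{hierarchy} is a rooted binary tree with leaf set $V$, whose nodes we identify with their sets of leaves. Each node $X$ has a height $h(X)$. Heights are $0$ at the leaves and do not decrease towards the root. The associated ultrametric $T(uv)$ is the height of the lowest common ancestor of $u$ and $v$. Its clusters at level $t\ge0$ are the maximal nodes of height at most $t$.

Let $\dens_t(X,Y)$ be the fraction of pairs $(u,v)\in X\times Y$ with $B(uv)\le t$. Let $\amb_t(X,Y)$ be the fraction with $B^{(5)}(uv)\le t<B(uv)$.

\begin{definition}[majority hierarchy]
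A hierarchy is a \emph{majority hierarchy} for $B$ if:
\begin{enumerate}
\item[(M1)] $\dens_t(X,Y)\ge0.8$ whenever $X$ and $Y$ are the children of a node of height $t$;
\item[(M2)] $\dens_t(X,Y)\le0.9$ whenever $X$ and $Y$ are distinct clusters at level $t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:round}
The ultrametric $T$ of a majority hierarchy satisfies $\|T-B\|_p\le46p\,\|B-B^{(5)}\|_p$.
\end{lemma}

The proof rests on the following expansion property.

\begin{claim}\label{clm:expand}
Let $X$ be a node, $t\ge h(X)$ and $F\subseteq X$. Let $\partial F$ be the set of vertices of $X\setminus F$ within four hops of $F$ in $G_t$. Then $\min\{|F|,|X\setminus F|\}\le2|\partial F|$.
\end{claim}
\begin{proof}
For a node $Y$, let $\core(Y)$ consist of the $u\in Y$ with $|N_{h(Y)}(u)\cap Y|>|Y|/2$. A leaf is its own core. Any two vertices of $\core(Y)$ are within two hops in $G_{h(Y)}$.

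By (M1) and induction, $\dens_{h(Y)}(Y,Y)\ge0.8$, and $\dens_{h(Y)}(Y',Y)\ge0.8$ for each child $Y'$ of $Y$. By Markov's inequality, $\core(Y)$ contains at least $3/5$ of each child, and hence at least $3/5$ of $Y$. Both $\core(Y)$ and $\core(Y')$ contain $3/5$ of $Y'$, so they intersect.

Call a node in the subtree of $X$ \emph{hit} if its core meets $F$, and \emph{missed} otherwise. If a missed node has a hit parent or a hit child, then its whole core lies in $\partial F$. Indeed, two hops lead to a vertex common to both cores, and two more lead to $F$.

Suppose $X$ is hit. Every vertex of $X\setminus F$ is a missed leaf, so the maximal missed nodes cover $X\setminus F$. They are disjoint and have hit parents. Hence $|X\setminus F|\le2|\partial F|$.

Suppose $X$ is missed. Every vertex of $F$ is a hit leaf, so it lies in a missed node that has a hit child. The maximal such nodes $Y$ are disjoint, and each satisfies $|F\cap Y|\le|Y\setminus\core(Y)|\le|\core(Y)|$. Hence $|F|\le|\partial F|$.
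\end{proof}

\begin{claim}\label{clm:product}
Let $X,Y$ be nodes of height at most $t$, possibly equal, and let $\beta=\dens_t(X,Y)$. Then $\beta(1-\beta)\le4\amb_t(X,Y)$.
\end{claim}
\begin{proof}
Choose $u\in X$ and $v\in Y$ independently and uniformly, and let $f$ be the indicator of $B(uv)\le t$. For a fixed $v$, apply Claim~\ref{clm:expand} to $F=X\cap N_t(v)$. It gives
\[
\Var_uf\le\frac{\min\{|F|,|X\setminus F|\}}{|X|}\le\frac{2|\partial F|}{|X|}.
\]
Every $u\in\partial F$ has $B^{(5)}(uv)\le t<B(uv)$. Thus $\E_v\Var_uf\le2\amb_t(X,Y)$, and the same bound holds for $\E_u\Var_vf$. The Efron--Stein inequality $\Var f\le\E_v\Var_uf+\E_u\Var_vf$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Write $A=B^{(5)}$ and $\omega=\|B-A\|_p$. All sums below are over pairs of points.

\emph{Overestimates.} For distinct clusters $X,Y$ at level $t$, (M2) and Claim~\ref{clm:product} give $\dens_t(X,Y)\le40\amb_t(X,Y)$. Since $T$ is constant on $X\times Y$, for every $t\ge0$ we get
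\[
\sum_{T>t}p(T-t)^{p-1}\,\mathbf 1[B\le t]\le40\sum_{T>t}p(T-t)^{p-1}\,\mathbf 1[A\le t<B].
\]
Integrating over $t$ yields $\|(T-B)_+\|_p^p\le40\big(\|(T-A)_+\|_p^p-\|(T-B)_+\|_p^p\big)$. Therefore
\[
(41/40)^{1/p}\,\|(T-B)_+\|_p\le\|(T-A)_+\|_p\le\|(T-B)_+\|_p+\omega .
\]
As $(41/40)^{1/p}\ge1+\frac1{41p}$, we obtain $\|(T-B)_+\|_p\le41p\,\omega$.

\emph{Underestimates.} Let $X$ be a cluster at level $t$, and let $s\ge t$. Since $\dens_s(X,X)\ge0.8$, Claim~\ref{clm:product} gives $1-\dens_s(X,X)\le5\amb_s(X,X)$. Summing over $X$,
\[
\sum_{T\le t}\mathbf 1[B>s]\le5\sum_{T\le t}\mathbf 1[A\le s<B]\qquad\text{for all }0\le t\le s.
\]
For fixed $s$, the weight $p(s-T)^{p-1}\mathbf 1[T\le s]$ is nonnegative and nonincreasing in $T$. On the finitely many values of $T$, it is thus a nonnegative combination of indicators $\mathbf 1[T\le t]$ with $t\le s$. Hence
\[
\sum_{T\le s}p(s-T)^{p-1}\,\mathbf 1[B>s]\le5\sum_{T\le s}p(s-T)^{p-1}\,\mathbf 1[A\le s<B].
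\]
Integrating over $s$ yields $\|(B-T)_+\|_p^p\le5\big(\|(B-T)_+\|_p^p-\|(A-T)_+\|_p^p\big)$. Therefore
\[
\|(B-T)_+\|_p-\omega\le\|(A-T)_+\|_p\le(4/5)^{1/p}\,\|(B-T)_+\|_p .
\]
As $(4/5)^{1/p}\le1-\frac1{5p}$, we obtain $\|(B-T)_+\|_p\le5p\,\omega$. Adding the two bounds proves the lemma.
\end{proof}

We build a majority hierarchy with a sampled version of the nearest-neighbor chain algorithm (see~\cite{Mur83}).

\begin{lemma}\label{lem:chain}
Using $\Ot(n^2)$ time and queries to $B$, and $\Ot(n)$ space, we can compute w.h.p.\ a majority hierarchy whose heights are entries of $B$.
\end{lemma}
\begin{proof}
Let $Q^-(X,Y)$ and $Q^+(X,Y)$ be the least $t$ with $\dens_t(X,Y)\ge0.8$ and $\dens_t(X,Y)\ge0.9$, respectively. The $0.85$-quantile $\widehat Q(X,Y)$ of $B$ on $O(\log n)$ fresh random pairs from $X\times Y$ lies between them w.h.p. We assume this for every evaluation. For disjoint $Y,Y'$ we have
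\begin{equation}\label{eq:reducible}
Q^+(X,Y\cup Y')\ge\min\{Q^+(X,Y),Q^+(X,Y')\}.
\end{equation}

We maintain a partition of $V$ into \emph{blocks}, initially singletons. We also maintain a stack of distinct blocks $X_1,\dots,X_j$ and numbers $\infty=d_0>d_1>\dots>d_{j-1}$. While there are at least two blocks, we do the following. If the stack is empty, push any block. Otherwise compute
\[
d=\min_{Z}\ \max\{h(X_j),\,h(Z),\,\widehat Q(X_j,Z)\}
\]
over the blocks $Z$ off the stack, with $d=\infty$ if there are none. If $d<d_{j-1}$, push a minimizer and set $d_j=d$. If not, then $j\ge2$; pop $X_{j-1}$ and $X_j$, and merge them into a block of height $d_{j-1}$.

We claim that the following invariants hold.
\begin{enumerate}
\item $h(X)\le Q^+(X,Z)$ for all distinct blocks $X,Z$.
\item For $i<j$ and every block $Z\ne X_i$,
\[
\max\{h(X_i),\,h(X_{i+1}),\,Q^-(X_i,X_{i+1})\}\le d_i\le Q^+(X_i,Z).
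\]
\end{enumerate}
The first invariant gives $Q^+(X_j,Z)\ge d$ for $Z$ off the stack. The second gives $Q^+(X_j,X_i)\ge d_i\ge d_{j-1}$ for $i<j$. Hence a push preserves the invariants. At a merge, each merged block $X$ has $Q^+(X,Z)\ge d_{j-1}$ for all blocks $Z\ne X$. By~\eqref{eq:reducible}, a merge preserves the invariants too.

The second invariant implies (M1) and the monotonicity of the heights. For (M2), let $X,Y$ be distinct clusters at level $t$, where $X$ is merged into its parent no later than $Y$. Just before that merge, $Y$ is a union of blocks $Z\ne X$. For each of them $Q^+(X,Z)$ is at least the height of the parent of $X$, which exceeds $t$. So $\dens_t(X,Y)<0.9$.

There are $n-1$ merges and $2(n-1)$ pushes. Each takes $\Ot(n)$ time and queries when the blocks are stored as arrays.
\end{proof}

\subsection{Main Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
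List the hubs and compute delays $y$ by Lemma~\ref{lem:delay}. Then compute a majority hierarchy for the matrix~\eqref{eq:B} by Lemma~\ref{lem:chain}, and let $T$ be its ultrametric.

Since $B^{(5)}\le B$, both $|B-T^*|$ and $B-B^{(5)}$ are bounded entrywise by $(B-T^*)_++(T^*-B^{(5)})_+$. Lemmas~\ref{lem:sandwich} and~\ref{lem:round} give
\[
\|T-D\|_p\le\|T-B\|_p+\|B-T^*\|_p+2\,\OPT=O(p^2)\cdot\cost(y+\eta)+2\,\OPT.
\]
By Lemma~\ref{lem:delay} and Claim~\ref{clm:noise}, $\cost(y+\eta)=O(\OPT+\cost(e))$. Finally, raise every zero distance between distinct points to $1$. This preserves the ultrametric inequality and increases no error.
\end{proof}

Theorem~\ref{thm:ultra} follows from Claim~\ref{clm:stream} and Theorem~\ref{thm:decode} with $e=0$.

\section{\texorpdfstring{$\ell_p$}{lp} Ultrametrics in Turnstile Streams}\label{sec:turnstile}

\subsection{Algorithm}

We use the standard guarantee of CountSketch. For a vector $x$, let $x_{-b}$ be $x$ with its $b$ largest coordinates in absolute value set to zero.

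\begin{fact}[\cite{CCF04}]\label{fact:cs}
For every integer $b\ge1$ there is a random linear map on $\mathbb Z^n$ with $O(b\log n)$ counters, an $\Ot(1)$-bit seed, and $\Ot(1)$ update and query time, with the following property. For any fixed $x$, w.h.p.\ the counters give an integer estimate of every coordinate of $x$ with error at most $\|x_{-b}\|_2/\sqrt b$.
\end{fact}

Let $\rho=(2n)^{\max\{0,\,1-2/p\}}$.

\begin{lemma}\label{lem:refine}
For every fixed $\gamma\in(0,1)$ we can maintain a linear summary of $D$ in $\Ot(n\rho)$ space, with $\Ot(1)$ time per update, that has the following property. Let $T'$ be an ultrametric with distances in $\{1,\dots,W\}$, given after the stream and independent of the randomness of the summary. Then in $\Ot(n^2)$ time and $\Ot(n\rho)$ space we obtain w.h.p.\ a sketch of accuracy $e$, where $\cost(e)\le\gamma\|D-T'\|_p$.
\end{lemma}
\begin{proof}
Place the tokens, and let $R_k$ be the set of vertices that carry a token of scale $k$. Put $\gamma'=\gamma/(2|\Sc|)$ and $b=\lceil4L\rho/\gamma'^2\rceil$. For each $(u,k)$, maintain a CountSketch with parameter $b$ of row $u$ of $D$ restricted to $R_k$. Given $T'$, subtract its entries from these summaries.

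Fix $(u,k)$. Let $x$ be row $u$ of $D-T'$, and set
\[
\lambda=\|x\|_p/k^{1/p},\qquad e_{u,k}=\lfloor\gamma'\lambda\rfloor.
\]
The vector $e$ does not depend on the tokens, and
\[
\cost(e)^p\le2|\Sc|\,\gamma'^p\,\|D-T'\|_p^p\le\gamma^p\|D-T'\|_p^p.
\]

Call $v$ \emph{heavy} if $|x_v|>\lambda$, and \emph{light} otherwise. There are at most $k$ heavy vertices. Moreover, $\sum_{v\text{ light}}x_v^2\le\rho k\lambda^2$. For $p\le2$ this follows from $x_v^2\le\lambda^{2-p}|x_v|^p$. For $p>2$ it follows from H\"older's inequality, which gives $\|x\|_2^2\le n^{1-2/p}\|x\|_p^2=(n/k)^{1-2/p}k\lambda^2$.

There are at most $2Ln/k$ tokens of scale $k$. So the expected number of tokens on heavy vertices is at most $2L$. The sum of $x_v^2$ over the tokens on light vertices has expectation at most $2L\rho\lambda^2$, and its terms are at most $\lambda^2$. By the Chernoff bound, w.h.p.\ the two quantities are at most $4L$ and $4L\rho\lambda^2$.

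As $b\ge4L$, Fact~\ref{fact:cs} estimates every $x_v$ with $v\in R_k$ within $\sqrt{4L\rho\lambda^2/b}\le\gamma'\lambda$. The error is an integer, so it is at most $e_{u,k}$. Add $T'(uv)$ to the estimate and clamp the result to $[0,W]$. This gives token values as in Definition~\ref{def:sketch}. One scan of the tokens for each $u$ produces the lists and radii.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turnstile} for ultrametrics]
Let $K=O(p^2)$ be the factor in Theorem~\ref{thm:decode}, and let $\gamma=1/(2K)$. Maintain $J=\lceil\log_2(2n^2W)\rceil$ independent copies of the summary of Lemma~\ref{lem:refine}.

After the stream, let $T_0$ have all distances equal to $1$. For $j=1,\dots,J$, apply the $j$-th copy to $T_{j-1}$, and decode the resulting sketch to get $T_j$. The matrix $T_{j-1}$ is independent of the $j$-th copy, so w.h.p.
\[
\|T_j-D\|_p\le K\cdot\OPT+\tfrac12\|T_{j-1}-D\|_p .
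\]
Since $\|T_0-D\|_p\le n^2W$, we get $\|T_J-D\|_p\le2K\cdot\OPT+1/2$. If $\OPT=0$, then $T_J=D$ by integrality. Otherwise $\OPT\ge1/2$, and $T_J$ is a $(2K+1)$-approximation.
\end{proof}

\subsection{Lower bound}

In the $\kappa$-party disjointness problem, each player holds a subset of a universe of size $N$. The sets are either pairwise disjoint, or they all share one \emph{special} element and are otherwise pairwise disjoint. The players must decide which case holds.

\begin{fact}[\cite{Gro09,Jay09}]\label{fact:disj}
Every randomized blackboard protocol for this problem with a sufficiently small constant error probability uses $\Omega(N/\kappa)$ bits, even with public randomness.
\end{fact}

This problem is the standard source of lower bounds for frequency moments~\cite{BJKS04}. In our setting, an approximate fit may simply ignore one special entry. We therefore hide that entry among many decoys.

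\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $D$ is an ultrametric, the output must equal $D$. There are $2^{\Omega(n)}$ ultrametrics with distances in $\{1,2\}$, so $\Omega(n)$ bits are needed. This settles $p\le2$.

Let $p>2$, and suppose the algorithm uses $S$ bits. Put
\[
m=\lfloor n/100\rfloor,\qquad N=\tbinom n2-m,\qquad\kappa=\lceil4\alpha(2000n)^{1/p}\rceil.
\]
Using public randomness, the players choose a uniform matching of $m$ pairs of $V$, and a uniform bijection from the universe to the other $N$ pairs. The first player sets all entries to $2\kappa$. Then each player in turn subtracts $1$ from the pairs of the matching and from the pairs in her own set, all in one lexicographic order. She then writes the memory state on the blackboard.

The last player obtains the output $T$. If at most $n$ pairs have $T(uv)<3\kappa/2$, she writes them down. The first two players report which of these pairs belong to their sets. The protocol answers ``intersecting'' exactly when they share one. It never errs on disjoint inputs.

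Suppose there is a special element. With probability at least $0.9$, its pair shares no point with the matching. Condition on this event. Then $D=\kappa$ on a matching $H$ of $m+1$ pairs, and $D\in\{2\kappa-1,2\kappa\}$ elsewhere. The stream is determined by $H$ and by the images of the non-special elements. Given these, the special pair is uniform in $H$.

The matrix equal to $\kappa$ on $H$ and to $2\kappa$ elsewhere is an ultrametric, and hence a tree metric. So with probability at least $2/3$ we have $\|T-D\|_p^p\le\alpha^pn^2$. A pair on which the test $T(uv)<3\kappa/2$ disagrees with membership in $H$ has error at least $\kappa/2-1\ge\kappa/4$. The number of such pairs is then at most
\[
(4\alpha/\kappa)^pn^2\le n/2000\le|H|/20.
\]
In this case the list is short enough to be written, and it contains $95\%$ of $H$. The protocol therefore finds the special element with probability at least $0.9\cdot\frac23\cdot0.95>\frac12$.

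A constant number of repetitions makes the error small. Fact~\ref{fact:disj} gives $\kappa S+O(n\log n)=\Omega(n^2/\kappa)$. Since $\kappa=\Theta(n^{1/p})$, we conclude that $S=\Omega(n^{2-2/p})$.
\end{proof}

\section{\texorpdfstring{$\ell_p$}{lp} Tree Metrics}

We use the reduction of~\cite{ABF99} with a random pivot, as~\cite{CDKP25} did for $\ell_0$. We include a proof of the version we need. Let $\OPT_{\rm tree}$ be the optimal tree-metric error. For a pivot $q\in V$ and $u\ne v$, define
\[
g(u)=W-D(qu)\ge0,\qquad D^q(uv)=D(uv)+g(u)+g(v)\in\{1,\dots,3W\}.
\]

\begin{lemma}\label{lem:pivot}
For at least $3/4$ of the pivots $q$, the following holds. Given row $q$ of $D$ and a $K$-approximate ultrametric $U$ for $D^q$, we can compute in $\Ot(n^2)$ time and $\Ot(n)$ space a tree metric $T$ with $\|T-D\|_p\le9(K+1)\,\OPT_{\rm tree}$. If $U$ is integral, so is $T$.
\end{lemma}
\begin{proof}
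Let $S^*$ be an optimal tree metric. Put $\xi=|D-S^*|$ and, for $u\neq v$,
\[
\Xi(uv)=\xi(uv)+\xi(qu)+\xi(qv).
\]
We have $\sum_{uv}(\xi(qu)+\xi(qv))^p\le2^{p-1}n\sum_u\xi(qu)^p$. The average of the right side over $q$ is $2^p\,\OPT_{\rm tree}^p$. By Markov's inequality, $\|\Xi\|_p\le9\,\OPT_{\rm tree}$ for at least $3/4$ of the pivots. Fix such a pivot.

Root the tree of $S^*$ at $q$. The quantity $2W+S^*(uv)-S^*(qu)-S^*(qv)$ equals $2W$ minus twice the depth of the lowest common ancestor of $u$ and $v$. Its positive part is therefore an ultrametric, and it differs from $D^q(uv)$ by at most $\Xi(uv)$. Hence $\|U-D^q\|_p\le K\|\Xi\|_p$.

Define the ultrametric $U'(uv)=\max\{U(uv),2g(u),2g(v)\}$ for $u\ne v$. Realize it as a tree whose leaves have height $0$ and in which $u$ and $v$ meet at height $U'(uv)/2$. This tree can be read off a minimum spanning tree of $U'$ within the stated time and space. The edge above leaf $u$ has length at least $g(u)$. Shorten it by $g(u)$. This gives the tree metric $T(uv)=U'(uv)-g(u)-g(v)$, for which $T-D=U'-D^q$.

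By the triangle inequality for $S^*$,
\[
2g(u)-D^q(uv)=D(qv)-D(qu)-D(uv)\le\Xi(uv),
\]
and the same holds with $u$ and $v$ exchanged. Thus $U\le U'\le\max\{U,D^q+\Xi\}$. It follows that $|T-D|\le|U-D^q|+\Xi$ entrywise, which proves the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}, and of Theorem~\ref{thm:turnstile} for tree metrics]
Choose $O(\log n)$ independent uniform pivots before the stream. For each pivot $q$ we compute an integral $O(p^2)$-approximate ultrametric for $D^q$, in one of two ways.
\begin{itemize}
\item \emph{One pass.} Maintain row $q$ exactly, and run the turnstile ultrametric algorithm with $3W$ in place of $W$. When the stream ends, $g$ is known. Feed the algorithm one more update $g(u)+g(v)$ for each pair $uv$. Its input is now $D^q$. The space used is $\Ot(n\rho)$, which is $\Ot(n)$ for $p\le2$.
\item \emph{Two passes, basic model.} Store row $q$ in the first pass. In the second pass, run the algorithm of Theorem~\ref{thm:ultra} on the entries of $D^q$.
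\end{itemize}
Lemma~\ref{lem:pivot} turns each ultrametric into a candidate tree. W.h.p.\ more than half of the candidates are within $R=O(p^2)\,\OPT_{\rm tree}$ of $D$. Call these candidates \emph{good}.

As in~\cite{CDKP25}, we choose among the candidates by comparing them with each other. Compute their pairwise $\ell_p$ distances in $\Ot(n^2)$ time. Among the balls that are centered at a candidate and contain more than half of the candidates, take one of smallest radius, and let $T$ be its center. The radius is at most $2R$, as any good center shows, and the ball contains a good candidate. Hence $\|T-D\|_p\le3R$.

Finally, suppose $T$ gives two distinct points distance zero. Then $\|T-D\|_p\ge1$. Lengthening every leaf edge by $1/n^2$ changes $T$ by at most $1$ in norm, so it at most doubles the error. Any remaining edges of length zero can be contracted.
\end{proof}

\end{document}
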